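\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\KM}{\mathbf{K}^M}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\jj}{\mathrm{j}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\kq}{\mathrm{kq}}
\newcommand{\KQ}{\mathrm{KQ}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\SH}{\mathrm{SH}}
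\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Lm}{L_{\mathrm{mot}}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\etop}{\eta_{\mathrm{top}}}
\newcommand{\cov}[1]{\langle #1\rangle}

\begin{document}
\title{Detecting $v_1$-periodic families over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that over every field, and at every prime other than the characteristic, the unit map from the motivic sphere spectrum to the connective image-of-$J$ spectrum is split surjective on homotopy groups in all nonnegative weights. Over $\mathbf{C}$, this contains the classical detection theorem for the image of $J$, and it extends the synthetic splitting of Carrick--Davies to the prime $2$. The main new ingredient is an orthogonal form of the motivic Adams conjecture. The $K$-theory of the base field is never computed.
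\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$ and a field $k$ whose characteristic is not $p$. At $p=2$, the motivic \emph{connective image-of-$J$ spectrum} of Bachmann--Hopkins \cite{BH} is defined by a fibre sequence
\[\jj\to \kq_{(2)}\xrightarrow{\psi^3-1}\Sigma^{4,2}\mathrm{ksp}_{(2)}.\]
At odd primes one replaces Hermitian by algebraic $K$-theory; see Df.~\ref{def:j}. Carrick--Davies \cite{CD} give a synthetic proof that the unit of the topological spectrum $\jj$ is surjective on homotopy groups. At odd primes they refine this to a split surjection on $\mathrm{BP}$-synthetic homotopy groups. Since even synthetic spectra model cellular $\mathbf{C}$-motivic spectra after $p$-completion \cite{Ps}, these are statements about the field $\mathbf{C}$. We prove the splitting over every field and at every prime.

\begin{theoremalph}\label{thA}
For all $s\in\Z$ and $w\geq 0$, the unit map
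\[\pi_{s,w}\1_{(p)}\to \pi_{s,w}\jj\]
over $k$ is a split surjection. The same is true of the corresponding Nisnevich homotopy sheaves, and of the homotopy groups of the $p$-completed spectra.
\end{theoremalph}

The case $k=\mathbf{C}$, $w=0$ gives \cite[Th.A]{CD} by Betti realisation. Some condition on the weight is necessary: Belmont--Isaksen--Kong \cite[\S1]{BIK} point out that over $\mathbf{R}$ the $2$-completed unit is not surjective. Th.~\ref{thA} shows that this failure, over $\mathbf{R}$ or any other field, only occurs in negative weights.

The splitting comes from a map of motivic spaces, so it persists with coefficients.

\begin{theoremalph}\label{thB}
For every compact pointed motivic space $X$ over $k$, the unit induces a split surjection $[\Sigma^\infty\Sigma^3X,\1_{(p)}]\to[\Sigma^\infty\Sigma^3X,\jj]$. In particular, for every smooth $k$-scheme $U$ of finite type and $s-3\geq w\geq0$, the map $(\1_{(p)})^{-s,-w}(U)\to\jj^{-s,-w}(U)$ is a split surjection.
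\end{theoremalph}

At $p=2$, the synthetic lift $\jj_{\mathrm{BP}}$ of \cite{CD} carries $\tau$-torsion classes that do not come from the sphere, and the splittings obtained there concern $E_\infty$-pages and filtered groups. The motivic spectrum $\jj$ gives a different synthetic lift, for which \cite[Th.C]{CD} holds at the prime $2$ as well.

\begin{theoremalph}\label{thC}
For $k=\mathbf{C}$ and $p=2$, the map $\pi_{*,*}\1^\wedge_2\to\pi_{*,*}\jj^\wedge_2$ has a $\Z_2[\tau]$-linear section, defined in all bidegrees.
\end{theoremalph}

The key to the prime $2$ is the following form of the Adams conjecture. For a quadratic bundle $(V,q)$, write $\Sph(V)$ for the unreduced fibrewise suspension of the affine quadric $q=1$, and write $\Hy$ for the hyperbolic plane.

\begin{theoremalph}\label{thD}
Suppose $\operatorname{char}k\neq2$. Let $V$ be a quadratic bundle on a smooth affine $k$-scheme $U$ which is Nisnevich-locally hyperbolic. Then $\psi^3V-[V]=[A]-r[\Hy]$ in $\GW_0(U)$ for a locally hyperbolic bundle $A$ such that $\Sph(A)\simeq \Sigma^{2r,r}\1$ in $\SH(U)_{(2)}$.
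\end{theoremalph}

\subsection{History and motivation}

The classical theorem goes back to Adams \cite{Ad} and the solution of his conjecture by Quillen and Sullivan \cite{Qu,Su}. The following motivic results are the closest to Th.~\ref{thA}.
\begin{itemize}
\item Over algebraically closed fields of characteristic zero, Culver--Quigley \cite{CQ} identify $\pi_{*,*}\jj^\wedge_2$ with the $v_1$-periodic stable stems. The surjectivity in Th.~\ref{thC} is implicit in their work.
\item Over general fields, Morel \cite{Mo} and R\"ondigs--Spitzweck--{\O}stv{\ae}r \cite{RSO,RSO2} describe $\pi_{s,w}\1$ for $s-w\leq2$, and Bachmann--Hopkins \cite{BH} show that $\1_{(2)}\to\jj$ is an equivalence after inverting $\eta$.
\item Bachmann--Burklund--Xu \cite{BBX} express the completed stable stems of a large class of fields, including those with all $p$-power roots of unity, in terms of synthetic homotopy groups.
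\end{itemize}
Over $\mathbf{C}$, one can list generators of $\pi_{*,*}\jj$ and lift them one at a time. Over a general field there is no such list, as these groups are assembled from twisted Galois cohomology. We therefore need an argument that lifts all classes at once.

\subsection{Unstable techniques}

In topology, such an argument is Sullivan's splitting of the space $SG$; we follow the account in \cite[Ch.V]{May}. The Adams conjecture gives a map from the fibre of $\psi^3-1$ to $SG$, and the cannibalistic class shows that this map splits the unit. Both steps meet new difficulties motivically.

First, Thom spaces of vector bundles only see the complex $J$-homomorphism, so at $p=2$ we must use quadrics. The usual proof of the Adams conjecture cubes the coordinates, but this does not preserve the quadric $\sum x_iy_i=1$. Instead, we map to a singular variety and show that it has the stable cohomotopy of the quadric we want.

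Second, the cannibalistic class is an unstable operation, and we must show that it acts invertibly on groups that we cannot compute. We deduce from the Freudenthal theorem of Asok--Bachmann--Hopkins \cite{ABH} that \emph{every} such operation acts by scalars on the graded pieces of the very effective filtration. The Chern character then determines whether these scalars are units.

\subsection*{Outline}
In \S\ref{sec:j} we construct $\jj$, and in \S\ref{sec:ops} we study unstable operations. Th.~\ref{thD} is proved in \S\ref{sec:adams}, which is independent of the preceding two sections. The cannibalistic class is computed in \S\ref{sec:rho}. In \S\ref{sec:detect} we prove Ths.~\ref{thA}, \ref{thB} and \ref{thC}.

\subsection*{Other work}
Unitary and orthogonal motivic $J$-homomorphisms appear in Hu--Kriz--Ormsby \cite{HKO}, and the spheres $\Sph(V)$ are studied by Hu \cite{Hu}. The motivic Adams conjecture for vector bundles is due to Ananyevskiy--Elmanto--R\"ondigs--Yakerson \cite{AERY}, who leave the Hermitian case to future work. The odd-primary case of Th.~\ref{thm:adams} is a variant of their theorem. Like them, we descend from the normaliser of a torus by the Becker--Gottlieb transfer \cite{BG} and Brown's trick. Balderrama \cite{Bal} has recently proved motivic and synthetic forms of another classical unstable splitting, the Kahn--Priddy theorem.

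\subsection*{Open questions}
We do not determine which fields satisfy Th.~\ref{thA} in negative weights. Also, our map of spaces is constructed separately for each finite range of degrees, and we do not prove that these maps assemble into a section of $\Omega^\infty\1_{(p)}\to\Omega^\infty\jj$.

\subsection{Notation}

Let $k_0$ be the prime field of $k$. Homotopy sheaves and the covers below commute with the essentially smooth base change from $k_0$ to $k$ \cite[Lm.B.1]{BHo}, so we work over $k_0$ unless we say otherwise.

Write $\upi_i=\upi_{i,0}$ for homotopy sheaves in weight zero. For $w\geq0$, the sheaf $\upi_{i+w,w}$ is the $w$-fold contraction of $\upi_i$. Connectivity and truncation of spectra refer to the homotopy $t$-structure. Put $\cC_n=\Sigma^{2n,n}\SH^{\mathrm{veff}}$, with cover $\tilde f_n$ and slice $\tilde s_n$; the effective versions are $f_n$ and $s_n$. Classifying spaces $BG$ and homotopy quotients are formed in Nisnevich sheaves. A \emph{$d$-equivalence} is a pointed map of connected motivic spaces which is bijective on $\upi_i$ for $i\leq d$.

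We treat all primes together using the following dictionary.
\begin{center}
\begin{tabular}{l|l|l}
 & $p=2$ & $p$ odd\\ \hline
$g$ & $3$ & a positive generator of $(\Z/p^2)^\times$\\
$E$ & $\KQ$ & $\KGL$\\
$R$ & $\1_{(2)}$ & the plus summand of $\1_{(p)}$\\
bundle & nondegenerate, quadratic, even rank & vector bundle\\
$\Hy$ & the plane with $q(x,y)=xy$ & the trivial line\\
$\Gamma_n=\mathrm{Aut}(\Hy^n)$ & $\mathrm{O}_{2n}$ & $\GL_n$\\
$G_n$ & $\Spin_{2n}$ & $\SL_n$\\
$Q(V)$ & $\{q=1\}$ & $V\smallsetminus 0$
\end{tabular}
\end{center}
Let $\Sph(V)$ be the cofibre of $\Sigma^\infty_+Q(V)\to\1$. As $Q(\Hy^n)\simeq\A^n\smallsetminus0$, we have $\Sph(\Hy^n)\simeq\Sigma^{2n,n}\1$. Put $K=E_{(p)}$, an $R$-algebra, and write $E\cov n=\tilde f_nE$ and $K\cov n=\tilde f_nK$. Over any field, $\pi_{0,0}R$ is $\GW_{(2)}$ or $\Z_{(p)}$. In both cases, an element is a unit exactly when its rank is prime to $p$.

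\subsection{Basic assumptions}\label{sec:assume}

We use the foundations in \cite{MV,Mo}, the six functors on $\SH$, unstable localisation at $p$ \cite{AFH}, and the following results. Statements about $\KQ$ assume $\operatorname{char}k\neq2$.
\begin{enumerate}
\item[(F1)] \cite{Ba} A spectrum lies in $\cC_n$ if and only if it is $n$-effective and $n$-connective. Moreover $\tilde f_n=f_n\tau_{\geq n}$, and $f_n$ preserves connectivity. The connectivity, or vanishing, of an effective spectrum is detected by the sheaves $\upi_i$. We have $\tilde s_n\KGL=\Sigma^{2n,n}H\Z$. For $n\equiv1,2,3$ modulo $4$, the spectrum $\Sigma^{-2n,-n}\tilde s_n\KQ$ is $H\Z/2$, $H\Z$, $0$, respectively. Finally, $\upi_i\tilde s_0\KQ=0$ for $i\geq2$.
\item[(F2)] \cite{Mo,Le,RSO,ARO} We have $s_0\1=H\Z$. After inverting the exponential characteristic, $\1\to\kq$ is an isomorphism on $s_0$ and on $\upi_0$, both spectra have $s_1=\Sigma^{1,1}H\Z/2$, and there is an exact sequence
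\[0\to\KM_2/24\to\upi_1\1\to\upi_1\kq\to0.\]
\item[(F3)] \cite[\S3]{BH} There is an $\mathbf{E}_\infty$-map $\psi=\psi^g\colon K\to K$, compatible with the forgetful map $\KQ\to\KGL$. It multiplies the Bott element of $\KGL$ by $g$, and that of $\KQ$ by $9(1+h)^2$, where $h\in\GW(k_0)$ is the hyperbolic class.
\item[(F4)] \cite{MV,ST} The tautological map $\Lm B\Gamma_\infty\to\Omega^\infty E$ is the inclusion of the component of zero.
\item[(F5)] \cite[\S3, Th.1, Rmk.2, \S6]{ABH} Let $\cW_n$ be the class of weakly $S^{2n,n}$-cellular spaces. Then $\Sigma^\infty\cW_n\subseteq\cC_n$ and $\Omega^\infty\cC_n\subseteq\cW_n$. If $n\geq2$ and $X\in\cW_n$, then the fibre of $X\to\Omega^\infty\Sigma^\infty X$ lies in $\cW_{2n-1}$. This last statement is the iterated Freudenthal theorem. In positive characteristic it holds after inverting the characteristic, and we only use it $p$-locally.
\item[(F6)] \cite[App.B]{LYZ} Smooth $k_0$-varieties are dualisable in $\SH(k_0)_{(p)}$.
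\end{enumerate}

\section{Motivic image-of-$J$ spectra}\label{sec:j}

\subsection{Construction of $\jj$}

Call $n\geq0$ \emph{admissible} if $p$ is odd or $n$ is even, and let $n^+$ be the next admissible integer. For admissible $n$, the group $\pi_{2n,n}E$ is $\GW(k_0)$ if $p=2$ and $4\mid n$, and is $\Z$ otherwise. Choose a generator $x_n$, with $x_0=1$. Its image in $\pi_{2n,n}\KGL$ is nonzero. Put $m(n)=n+2$ if $p=2$ and $4\mid n$, and $m(n)=n+1$ otherwise. By (F1), $K\cov{m(n)}=K\cov{n^+}$.

\begin{lemma}\label{lem:cell}
For admissible $n$, the cofibre of $x_n\colon\Sigma^{2n,n}\1_{(p)}\to K\cov n$ lies in $\cC_{m(n)}$.
\end{lemma}

\begin{proof}
Let $D$ be the cofibre, desuspended by $S^{2n,n}$. It is very effective. If $\tilde s_nE=\Sigma^{2n,n}H\Z$, then $x_n$ induces an equivalence on the lowest slice and the surjection $\mathbf{K}^{MW}_*\to\KM_*$ on the lowest homotopy module. Hence $D\in\cC_1$.

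In the remaining case, Bott periodicity identifies $D$ with $\kq_{(2)}/\1_{(2)}$. By (F1) and (F2), $D$ is $1$-effective and $2$-connective, so $s_1D$ is $2$-connective. But $s_1D$ is the cofibre of an endomorphism of $\Sigma^{1,1}H\Z/2$, which is either zero or the identity. It must be the identity, so $s_1D=0$ and $D\in\cC_2$.
\end{proof}

\begin{mydef}\label{def:j}
As $\psi$ is unital, $\psi-1\colon K\cov0\to K\cov0$ factors canonically through $K\cov0/\1_{(p)}$. By Lm.~\ref{lem:cell} it lifts to a map $\varphi\colon K\cov0\to K\cov{0^+}$. Let $\jj$ be the fibre of $\varphi$, and let $\J=K^{h\psi}$ be the fibre of $\psi-1\colon K\to K$.
\end{mydef}

By construction, the unit of $\J$ factors as $\1_{(p)}\to R\to\jj\to\J$. At $p=2$ we have $K\cov2=\Sigma^{4,2}\mathrm{ksp}_{(2)}$, and $\jj$ is the spectrum $\mathrm{j}_o$ of \cite[Df.3.33]{BH}.

\subsection{Homotopy sheaves in low degrees}

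Put $\Pi_i=\upi_iK\cov2$. Then $\Pi_i=0$ for $i\leq1$, and $\Pi_2=(\KM_2)_{(p)}$.

\begin{lemma}\label{lem:low}
\begin{enumerate}
\item The map $\Pi_i\to\upi_iK$ is injective, and is bijective for $i\geq3$. If $p$ is odd, it is bijective for $i=2$, and $\psi-1$ is invertible on $\upi_1K$. If $p=2$, then $\upi_2K=\Pi_2\oplus\Z/2\{\etop^2\}$.
\item The map $\upi_i\jj\to\upi_i\J$ is bijective for $i\geq2$. For $i=1$ it is injective, and is bijective if $p$ is odd.
\item The spectrum $\jj$ is connective, and $\upi_0R\cong\upi_0\jj$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F1), $\upi_i(E\cov0/E\cov2)$ vanishes for $i\geq3$. For $i=2$ it is $0$ if $p$ is odd and $\Z/2$ if $p=2$. In the latter case the generator is $\etop^2$. Indeed, over $\bar k_0$ the group $\KM_2$ is divisible, whereas $\etop^2$ is not divisible by $2$, as $2$-complete Hermitian $K$-theory is then topological \cite{Fr,Ka}. For odd $p$, the operation $\psi-1$ acts on $\upi_1K=(\Gm)_{(p)}$ by the unit $g-1$. This proves (1).

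The cofibre of the map from $\jj$ to the fibre of $\psi-1$ on $K\cov0$ is $\Sigma^{-1}K\cov0/K\cov{0^+}$, which gives (2). Part (3) follows from the defining fibre sequence, (1), and (F2).
\end{proof}

\section{Unstable operations on $K$-theory}\label{sec:ops}

Put $\cB=\Omega^\infty E\cov2$. We first approximate this space geometrically, and then study arbitrary pointed maps from the approximations to $\Omega^\infty K$.

\subsection{Geometric models}

Let $\St_{a,b}=\Gamma_b/\Gamma_{b-a}$ be the Stiefel variety, with its action of $\Gamma_a$.

\begin{lemma}\label{lem:models}
\begin{enumerate}
\item Let $Z$ be a pointed sheaf such that $\Lm Z$ is simply connected with $\upi_2\cong\KM_2$. Then every pointed map $Z\to B\Gamma_r$ lifts to $BG_r$.
\item There is an equivalence $\Lm BG_\infty\simeq\cB$ over $\Omega^\infty E$.
\item Given $d$, the maps $\Lm BG_r\to\cB$ and $\Lm(\St_{a,b}/G_a)\to\cB$ are $d$-equivalences when $r$, $a$ and $b-a$ are large.
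\end{enumerate}
\end{lemma}

\begin{proof}
For odd $p$, part (1) follows from the fibre sequence $B\SL_r\to B\GL_r\to B\Gm$. Both spaces in (2) are then the universal cover of $\Lm B\GL$.

For $p=2$, the determinant and the spinor norm are locally surjective, so there are fibre sequences
\[B\mathrm{SO}_{2r}\to B\mathrm{O}_{2r}\to B\Z/2,\qquad B\Spin_{2r}\to B\mathrm{SO}_{2r}\to B(B_{\text{\'et}}\mu_2).\]
The last space has only two homotopy sheaves, $\upi_1=\Gm/2$ and $\upi_2=\mu_2$. Both base spaces are $\A^1$-local, so $\Lm$ preserves these sequences. The only obstruction to (1) lies in $\mathrm{Hom}(\KM_2,\mu_2)$. This group vanishes, because $\KM_2$ is generated by the image of $\Gm^{\wedge2}$ and $\mu_2$ is constant.

The same argument, with (F4), lifts $\cB\to\Omega^\infty E$ to $\Lm B\Spin$. Both spaces are simply connected, the second because split spin groups are $\A^1$-connected. Their maps to $\Omega^\infty E$ are bijective on $\upi_i$ for $i\geq3$, and injective on $\upi_2$ with cokernel $\Z/2$. Hence the lift is an equivalence.

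For (3), the maps $\St_{a,b}/G_a\to BG_a$ and $BG_r\to BG_{r+1}$ are Nisnevich-locally trivial bundles whose fibres are Stiefel varieties. By Witt's extension theorem when $p=2$, the variety $\St_{a,b}$ is an iterated bundle of split affine quadrics or punctured affine spaces. These are motivic spheres \cite{ADF}, and they are $\A^1$-$(b-a-1)$-connected. By descent, a bundle with $\A^1$-$d$-connected fibre induces an equivalence on maps to any $d$-truncated motivic space. This gives (3).
\end{proof}

\subsection{Operations act by scalars}

\begin{lemma}\label{lem:counit}
For $n\geq2$, the fibre of the counit $\Sigma^\infty\Omega^\infty K\cov n\to K\cov n$ lies in $\cC_{2n-1}$.
\end{lemma}

\begin{proof}
Write the fibre as $\Sigma\Phi$, and put $m=2n-1$ and $X=\Omega^\infty K\cov n$. The spectrum $\Phi$ is very effective. The unit $X\to\Omega^\infty\Sigma^\infty X$ is a section of $\Omega^\infty$ of the counit, so its fibre is $\Omega^\infty\Phi$. By (F5), $\Omega^\infty\Phi\in\cW_m$.

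Let $D=\Phi/\tilde f_m\Phi$. Every pointed map from a space in $\cW_m$ to $\Omega^\infty D$ or to $\Omega^{\infty+1}D$ is null. In particular $\Omega^\infty\Phi\to\Omega^\infty D$ is null. Hence $\upi_0D=0$, and $\Omega^{\infty+1}D$ is a retract of $\Omega^\infty\tilde f_m\Phi\in\cW_m$, so it is contractible. As $D$ is very effective, $D=0$.
\end{proof}

For admissible $n\geq2$, let $\Fil^n\subseteq\Pi_i$ be the image of $\upi_iK\cov n$. It vanishes for $n>i$. Given a $d$-equivalence $Y\to\cB$, we identify $(\upi_iY)_{(p)}$ with $\Pi_i$ for $i\leq d$, and we regard $x_n$ as an element of $\pi_{2n,n}Y$ for $2\leq n\leq d$.

\begin{prop}\label{prop:scalar}
Let $Y\to\cB$ be a $d$-equivalence and let $\theta\colon Y\to\Omega^\infty K$ be any pointed map. For admissible $2\leq n\leq d$, write $\theta_*x_n=u_nx_n$ with $u_n\in\pi_{0,0}R$. Then for $i\leq d$, the map $\theta_*$ carries $\Fil^n\subseteq\Pi_i$ to itself and acts on $\Fil^n/\Fil^{n^+}$ as multiplication by $u_n$.
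\end{prop}

We call the rank of $u_n$ the \emph{$n$th degree} of $\theta$ and denote it by $\deg_n\theta$.

\begin{proof}
Put $K'=\tau_{\leq d}K$. As $\Omega^\infty K'$ is $d$-truncated and $p$-local, the composite $Y\to\Omega^\infty K'$ extends over $\cB$, and then over its localisation $\Omega^\infty K\cov2$. Restricting and taking the adjoint gives
\[\bar\theta\colon\Sigma^\infty\Omega^\infty K\cov n\to K'.\]
Let $\iota$ be the map with the same source and target induced by the counit. Then $\bar\theta-u_n\iota$ vanishes on $x_n$, so it factors through the cofibre of
\[x_n\colon\Sigma^{2n,n}\1_{(p)}\to\Sigma^\infty\Omega^\infty K\cov n.\]
Put $m=m(n)$, and note that $m\leq2n-1$. By Lms.~\ref{lem:cell} and \ref{lem:counit}, this cofibre is an extension of objects of $\cC_m$. Hence $\bar\theta-u_n\iota$ lifts to $\tilde f_mK'$.

So for any local section $y$ of $\upi_iK\cov n$, the difference $\theta_*y-u_ny$ comes from $\upi_i\tilde f_mK'$. By (F1), the fibre of $\tilde f_mK\to\tilde f_mK'$ is $(d+1)$-connective. The difference therefore comes from $\upi_iK\cov m=\upi_iK\cov{n^+}$.
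\end{proof}

\section{The Adams conjecture for quadrics}\label{sec:adams}

In this section the base field is $k$. Let $U$ be a smooth affine scheme and let $V$ be a bundle on $U$ which is \'etale-locally isomorphic to $\Hy^n$, with $n\geq1$. The class $\psi^gV$ is the usual Newton polynomial in the exterior powers of $V$, and it is additive in $V$. For $p=2$ it is
\[\psi^3V=V^3-3V\lambda^2V+3\lambda^3V\in\GW_0(U).\]

\subsection{Reduction to monomial bundles}

Let $P$ be a Sylow $p$-subgroup of $\Sigma_n$, and put $N=\Gamma_1\wr P\subseteq\Gamma_n$. Let $\pi\colon U'\to U$ be the scheme of reductions of the structure group of $V$ to $N$. It is smooth and affine, with fibre $\Gamma_n/N$. We have $\pi^*V=f_*W$, where $f\colon I\to U'$ is finite \'etale of degree $n$ and $W$ is a $\Gamma_1$-bundle on $I$. For $p=2$, the form on $f_*W$ is $\Tr\circ q$.

The $g$th power map of $\Gm$ extends to $\Gamma_1$; for $\mathrm{O}_2=\Gm\rtimes C_2$ we use the identity on $C_2$. This endomorphism defines a bundle $W^{(g)}$. Raising coordinates to the $g$th power defines a map of schemes $W\to W^{(g)}$, written $w\mapsto w^g$. For $p=2$ it satisfies $q(w^3)=q(w)^3$.

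\begin{lemma}\label{lem:psi}
We have $\pi^*\psi^gV=[f_*W^{(g)}]$.
\end{lemma}

\begin{proof}
For odd $p$, this holds in the representation ring of $N$ by comparing (Brauer) characters. The point is that $\sigma$ and $\sigma^g$ have the same fixed points for $\sigma\in P$.

Let $p=2$. We first compute with orthogonal representations of $\mathrm{O}_2$. Take a basis $v_+,v_-$ of isotropic vectors which pair to $1$ and are swapped by $C_2$. The monomial basis of $W^{\otimes3}$ shows that $W^3=W^{(3)}+3W$. The vector $\omega=v_+\wedge v_-$ pairs with itself to $-1$ and is negated by $C_2$. So $v_+\otimes\omega$ and $-v_-\otimes\omega$ give an isometry $W\lambda^2W\cong W$. As $\lambda^3W=0$, we obtain $\psi^3W=W^{(3)}$.

As $P$ is a $2$-group, $f$ is a disjoint union of composites of double covers. It remains to show that $\psi^3f_*M=f_*\psi^3M$ for a double cover $f$ and any form $M$. Write $\bar M$ for the Galois conjugate, so that $f^*f_*M=M\perp\bar M$ and $f_*\bar z=f_*z$. The projection formula and the orthogonal decomposition of $\lambda^i(M\perp\bar M)$ give
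\begin{align*}
(f_*M)^3&=f_*(M^3+3M^2\bar M),\\
f_*M\cdot\lambda^2f_*M&=f_*(M\lambda^2M+M^2\bar M+\bar M\lambda^2M),\\
\lambda^3f_*M&=f_*(\lambda^3M+\bar M\lambda^2M).
\end{align*}
The mixed terms cancel in $\psi^3f_*M$.
\end{proof}

\subsection{A stable map between quadrics}

Now let $X$ be any noetherian scheme of finite dimension, with $2$ invertible if $p=2$. Let $f\colon I\to X$ be finite \'etale of degree $n$, and let $W$ be a $\Gamma_1$-bundle on $I$.

Suppose first that $p=2$. Let $T=f_*\A^1$ be the Weil restriction, a vector bundle over $X$. For $l\in\{1,3\}$, put
\[M_l=\{(t,w)\in T\times_Xf_*W^{(3)}: q(w)=t^l\},\]
where $q(w)\in T$ is computed on $I$, before taking the trace. Let $h_l\colon M_l\to T$ be the projection. The formula $\mu(t,w)=(t,tw)$ defines a map $\mu\colon M_1\to M_3$ over $T$. It is equivariant for the actions
\begin{equation}\label{eq:scale}
\lambda\cdot(t,w)=(\lambda^2t,\lambda^lw)
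\end{equation}
of the multiplicative monoid $\A^1$.

\begin{lemma}\label{lem:contract}
The map $\mu^*\colon h_{3*}\1\to h_{1*}\1$ is an equivalence in $\SH(T)$.
\end{lemma}

\begin{proof}
We induct on $n$, for all bases $X$ at once. The case $n=0$ is trivial. Let $\mathcal{F}$ be the cofibre of $\mu^*$.

Pass to the finite \'etale $X$-scheme of decompositions $I=I_0\sqcup I_1$ with $I_1$ nonempty. Over it $T=T_0\times T_1$, and we let $T_1^\circ\subseteq T_1$ be the open subscheme of units. The schemes $T_0\times T_1^\circ$ form a Nisnevich cover of the complement of the zero section of $T$. Indeed, a nonzero field-valued point $t$ determines such a decomposition over the same field, by its support.

Over $T_0\times T_1^\circ$, the scheme $M_l$ is the product of the corresponding scheme for $I_0$ with a smooth $T_1^\circ$-scheme $M^\circ$, and $\mu$ is an isomorphism on this second factor. By smooth base change, $\mu^*$ is here obtained from the map for $I_0$ by pulling back to $T_0\times M^\circ$ and pushing forward. It is an equivalence by induction.

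Thus $\mathcal{F}$ is supported on the zero section. By localisation, it vanishes if its pushforward to $X$ does. This holds because the actions \eqref{eq:scale} contract both $M_1$ and $M_3$ onto $X$.
\end{proof}

\begin{prop}\label{prop:gamma}
Let $p$ be any prime and $n\geq1$. For every bundle $C$ on $X$ there is a map
\[\gamma\colon\Sph(f_*W\oplus C)\to\Sph(f_*W^{(g)}\oplus C)\]
in $\SH(X)$, compatible with base change, which has degree $\pm g^n$ at every geometric point.
\end{prop}

\begin{proof}
For odd $p$, use $(w,c)\mapsto(w^g,c)$. Suppose $p=2$, and write $\1^Y\in\SH(X)$ for the pushforward of $\1$ from an $X$-scheme $Y$. Put
\[D=\{(t,c)\in T\times_XC:\Tr\,t+q(c)=1\},\qquad Q_l=D\times_TM_l.\]
Then $Q_1=Q(f_*W^{(3)}\oplus C)$, and we have maps
\[Q(f_*W\oplus C)\xrightarrow{\ \sigma\ }Q_3\xleftarrow{\ \mu\ }Q_1,\qquad\sigma(w,c)=(q(w),w^3,c).\]

We claim that $\mu^*\colon\1^{Q_3}\to\1^{Q_1}$ is an equivalence. The scheme $D$ is smooth over $X$. The map $\Gm\times D\to T$ sending $(\lambda,t,c)$ to $\lambda^2t$ is also smooth. Indeed, where $c\neq0$ the projection $D\to T$ is already submersive. Where $c=0$ we have $\Tr\,t=1$, so $\ker\Tr$ and the scaling direction span $T$. By \eqref{eq:scale}, the pullback of $\mu\colon M_1\to M_3$ along this smooth map is $\Gm\times Q_1\to\Gm\times Q_3$. Lm.~\ref{lem:contract} and smooth base change show that $\1^{\Gm\times Q_3}\to\1^{\Gm\times Q_1}$ is an equivalence. The map in the claim is a retract of this one.

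An affine quadric bundle $Q$ is the complement of a smooth divisor in a smooth projective bundle. So $\Sigma^\infty_+Q$ is dualisable with dual $\1^Q$, compatibly with base change. The dual of $\sigma^*(\mu^*)^{-1}$ is a map over $\1$, and we let $\gamma$ be the induced map of cofibres. It commutes with base change, as the exchange maps are natural in $\sigma$ and $\mu$.

At a geometric point all the data are split, and hence pulled back from $\Z[1/2]$. The degree is constant on $\operatorname{Spec}\Z[1/2]$, being the image of $\gamma$ in $K_0$. We may therefore compute it by complex realisation \cite{Ay}. Each of the two smooth quadrics retracts onto the unit sphere
\[\Big\{\big((x_i,\bar x_i)_{i\leq n},(z_j,\bar z_j)_j\big):\sum|x_i|^2+\sum|z_j|^2=1\Big\},\]
where the $(z_j,\bar z_j)$ are coordinates on $C$. On this sphere, $\sigma$ is the composite of $\mu$ with the self-map $x_i\mapsto x_i^3/|x_i|^2$. That self-map has degree $3^n$.
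\end{proof}

\subsection{Descent by the transfer}

For a Nisnevich sheaf $Z$, let $\SH(Z)$ be the limit of the categories $\SH(X)$ over smooth schemes $X\to Z$. Th.~\ref{thD} is the case $p=2$ and $Z=U$ of the following.

\begin{theorem}\label{thm:adams}
Let $Z\to U$ be a map of sheaves over which $V$ is Nisnevich-locally isomorphic to $\Hy^n$. For all large $r$ there is a bundle $A$ on $U$ with
\[[A]-r[\Hy]=\psi^gV-[V]\]
which is locally isomorphic to $\Hy^r$ over $Z$, and which admits an equivalence $\Sph(A)\otimes R\simeq\Sigma^{2r,r}R$ in $\SH(Z)$.
\end{theorem}

\begin{proof}
On an affine scheme every bundle is a summand of some $\Hy^r$, and bundles with the same class become isomorphic after adding copies of $\Hy$. So for large $r$ we can choose $A$ as displayed, and a bundle $C$ on $U'$, such that
\[f_*W\oplus C\cong\Hy^r,\qquad f_*W^{(g)}\oplus C\cong\pi^*A.\]
The second isomorphism uses Lm.~\ref{lem:psi}. As $\psi^g\Hy=\Hy$, the bundle $A$ is locally stably trivial over $Z$. It is thus locally trivial, by Witt cancellation over local rings when $p=2$.

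Put $\zeta=\Sigma^{-2r,-r}\Sph(A)$. Pr.~\ref{prop:gamma} gives a map $\gamma\colon\1\to\pi^*\zeta$ over $U'$, with adjoint $\pi_\#\1\to\zeta$. Now pull back to $Z$ and localise at $p$. There $\pi$ is Nisnevich-locally trivial with fibre $\Gamma_n/N$, so $\pi_\#\1$ is dualisable by (F6). Composing with the Becker--Gottlieb transfer gives
\[\delta\colon\1_{(p)}\to\pi_\#\1_{(p)}\to\zeta_{(p)}.\]

At a field-valued point of $Z$, the map $\delta$ is an endomorphism of $\1_{(p)}$, whose rank we can compute in motivic cohomology. The variety $\Gamma_n/N$ is geometrically connected, so $\gamma$ induces a constant $\pm g^n$ in its $H^{0,0}$. Hence $\delta$ has rank $\pm g^n\chi$, where $\chi$ is the \'etale Euler characteristic of $\Gamma_n/N$.

This variety is the quotient of $\mathrm{SO}_{2n}/\mathbf{T}$ or $\GL_n/\mathbf{T}$, for a maximal torus $\mathbf{T}$, by a subgroup of index $[\Sigma_n:P]$ in the Weyl group. The rational cohomology of the latter variety is the regular representation, in even degrees. So $\chi=[\Sigma_n:P]$, and the rank of $\delta$ is prime to $p$. Thus $\delta\otimes R$ is an equivalence at every point of every smooth scheme over $Z$, and hence is an equivalence.
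\end{proof}

\section{The cannibalistic class}\label{sec:rho}

Let $\GL_1R$ be the sheaf of units of $R$ and $\SL_1R$ the component of $1$, and likewise for $K$. These are sheaves of connective spectra. The homotopy sheaves of $B\SL_1R$ and $B\SL_1K$ are strictly $\A^1$-invariant, so both spaces are motivic. Let $\cO$ be the fibre of $B\SL_1R\to B\SL_1K$, or equivalently the quotient $\SL_1K/\SL_1R$. As $\psi$ is a map of $\mathbf{E}_\infty$-$R$-algebras, the map $\psi/1$ factors as
\[\SL_1K\to\cO\xrightarrow{\ c\ }\SL_1K.\]
Here $c$ sends an orientation $u$ to $\psi(u)/u$. In positive degrees, the homotopy sheaves of the fibre of $\psi/1$ are those of $\J$, compatibly with the unit.

Let $r>0$ be divisible by $4$ and let $V$ be the tautological bundle on $BG_r$. The module $\Sigma^{-2r,-r}\Sph(V)\otimes R$ defines a pointed map $BG_r\to B\GL_1R$. The group $G_r$ is $\A^1$-connected and $\upi_0R$ is $\A^1$-invariant, so this map lifts to
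\[\xi\colon BG_r\to B\SL_1R.\]
We will use the following consequence of the same invariance. If $Z$ is $\A^1$-connected, then a pointed map $Z\to B\SL_1R$ is null as soon as the associated module is trivial, and likewise for $K$.

Write $\ch_n$ for the components of the Chern character, applied after the forgetful map to $\KGL$. Let $B_n$ be the Bernoulli numbers. Put $\epsilon=2$ if $p=2$, and $\epsilon=1$ otherwise.

\begin{prop}\label{prop:rho}
The map $\xi$ lifts to a pointed map $o\colon\Lm BG_r\to\cO$. Put $\rho=c\circ o$. For even $n\geq2$ and $y\in\pi_{2n,n}\Lm BG_r$, we have
\[\ch_n(\rho_*y)=\lambda_n\ch_n(y^*V),\qquad\lambda_n=\frac{(g^n-1)B_n}{\epsilon n}.\]
If $n\geq2$ is admissible and $p\mid g^n-1$, then $n$ is even and $\lambda_n\in\Z_{(p)}^\times$.
\end{prop}

\begin{proof}
For odd $p$, let $u$ be the Thom class of $V$ in $\KGL$. For $p=2$ we follow Atiyah--Bott--Shapiro \cite{ABS}. As $8\mid2r$, the half-spin representations $\Delta^\pm$ carry invariant nondegenerate symmetric forms. Clifford multiplication by a vector with $q=1$ is an isometry $\Delta^+\to\Delta^-$ \cite{Ch}. This trivialises $[\Delta^+]-[\Delta^-]$ over $Q(V)$, and so defines a map $u\colon\Sph(V)\to\KQ$ over $BG_r$.

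Restrict to a split maximal torus $\mathbf{T}\subseteq G_r$. There $V$ is $\Lambda\oplus\Lambda^\vee$ if $p=2$ and is $\Lambda$ otherwise, where $\Lambda=\bigoplus_{i=1}^rL_i$. In both cases $\Sph(V)$ is the Thom spectrum of $\Lambda$; for $p=2$ this is because $Q(V)\to\Lambda\smallsetminus0$ is an affine bundle. The restriction of $u$ along $\1\to\Sph(V)$ has image
\[\pm\prod_i(L_i^{1/2}-L_i^{-1/2})\]
in the domain $\KGL^{0,0}(B\mathbf{T})$; for odd $p$ this uses $\det\Lambda=1$. This product is a unit multiple of the Euler class of $\Lambda$. Hence $u$ maps to a unit multiple of the Thom class of $\Lambda$. On the fibre over the base point, $u$ is therefore a power of the Bott element times a scalar of rank $\pm1$. Dividing by this fibre class gives a $K$-orientation of $\xi$. It defines $o$, which factors through $\Lm BG_r$ as $\cO$ is motivic.

Put $y_i=c_1(L_i)$. Applying $\psi$ to the restriction of $u$ gives, as in \cite{Ad},
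\[\ch(\rho)=\prod_i\frac{\sinh(gy_i/2)}{g\sinh(y_i/2)}\]
on $B\mathbf{T}$. For even $n$ we have $\ch_n(V)=\epsilon\sum_iy_i^n/n!$, and
\[\log\frac{\sinh(y/2)}{y/2}=\sum_{n\geq2\text{ even}}\frac{B_n}{n}\frac{y^n}{n!}.\]
So $\log\ch(\rho)=\sum\lambda_n\ch_n(V)$. Rational motivic cohomology of $BG_r$ injects into that of $B\mathbf{T}$, by the transfer, so this identity holds on $BG_r$. Products vanish on a sphere, which gives the stated formula.

Finally, let $n$ be admissible with $p\mid g^n-1$. Then $n$ is even and divisible by $p-1$. We have $v_p(B_n)=-1$ by von Staudt's theorem, and $v_p(g^n-1)=1+v_p(\epsilon n)$. Hence $\lambda_n$ is a unit.
\end{proof}

\section{Detection results for $\jj$}\label{sec:detect}

\subsection{A splitting in a range of degrees}

For a sheaf $M$ with an action of $\psi$, write $M^\psi$ and $M_\psi$ for the kernel and cokernel of $\psi-1$. There are exact sequences
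\begin{equation}\label{eq:J}
0\to(\upi_{i+1}K)_\psi\to\upi_i\J\to(\upi_iK)^\psi\to0.
\end{equation}
By Lm.~\ref{lem:low}, for $i\geq1$ the outer terms contain $(\Pi_{i+1})_\psi$ and $\Pi_i^\psi$.

\begin{prop}\label{prop:main}
For every $d\geq2$ there are a pointed motivic space $F$ and a pointed map $e\colon F\to\SL_1R$ with the following property. For $1\leq i<d$, the composite
\[(\upi_iF)_{(p)}\xrightarrow{e_*}\upi_iR\to\upi_i\J\]
is injective, and in \eqref{eq:J} its image is an extension of $\Pi_i^\psi$ by $(\Pi_{i+1})_\psi$. In particular, the composite is an isomorphism if $i\geq3$ or $p$ is odd.
\end{prop}

\begin{proof}
Choose $a$ and $b-a$ large. Put $Z=\St_{a,b}/G_a$ and $Y'=\Lm Z$, so that $Y'\to\cB$ is a $d$-equivalence by Lm.~\ref{lem:models}. The sheaf $Z$ maps to the smooth affine scheme $U=\Gamma_b/(\Gamma_a\times\Gamma_{b-a})$. The tautological bundle $V$ on $U$ is locally trivial over $Z$.

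Apply Th.~\ref{thm:adams} with $r$ large and divisible by $4$. The bundle $A$ gives a pointed map $Z\to B\Gamma_r$, which lifts to $BG_r$ by Lm.~\ref{lem:models}(1). Localising, we obtain
\[\phi\colon Y'\to Y=\Lm BG_r,\]
where $Y\to\cB$ is also a $d$-equivalence. By Th.~\ref{thm:adams}, $\xi\phi$ is null. Hence $o\phi$ lifts to a map $\rho'\colon Y'\to\SL_1K$. Let $F$ be the fibre of $\phi$. We obtain a diagram of horizontal fibre sequences
\[\begin{tikzcd}
F\ar[r]\ar[d,"e"]&Y'\ar[r,"\phi"]\ar[d,"\rho'"]&Y\ar[d,"o"]\\
\SL_1R\ar[r]\ar[d]&\SL_1K\ar[r]\ar[d,equal]&\cO\ar[d,"c"]\\
\mathrm{fib}(\psi/1)\ar[r]&\SL_1K\ar[r,"\psi/1"]&\SL_1K.
\end{tikzcd}\]
We translate by $-1$ to regard $\rho$ and $\rho'$ as pointed maps to $\Omega^\infty K$. By Pr.~\ref{prop:scalar}, for $i\leq d$ the outer right square induces a commutative square of filtered sheaves
\begin{equation}\label{eq:square}
\begin{tikzcd}
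\Pi_i\ar[r,"\phi_*"]\ar[d,"\rho'_*"']&\Pi_i\ar[d,"\rho_*"]\\
\Pi_i\ar[r,"\psi-1"]&\Pi_i,
\end{tikzcd}
\end{equation}
in which all four maps act by scalars on each $\Fil^n/\Fil^{n^+}$.

We compute their degrees with the Chern character. The underlying $K$-theory class of $\phi$ is $\psi^gV-[V]$, so
\[\deg_n\phi=\deg_n(\psi-1)=g^n-1.\]
For even $n$, Pr.~\ref{prop:rho} gives $\deg_n\rho=\lambda_n$. Evaluating $(\psi/1)\rho'\simeq\rho\phi$ on $x_n$ and using Pr.~\ref{prop:rho} again gives $(g^n-1)\deg_n\rho'=\lambda_n(g^n-1)$. Hence $\deg_n\rho'=\lambda_n$ as well.

Consider the $n$th graded piece of \eqref{eq:square}. If $p\nmid g^n-1$, both horizontal maps are invertible. If $p\mid g^n-1$, both vertical maps are invertible by Pr.~\ref{prop:rho}. In either case its total complex is acyclic. As the filtration is finite, the total complex of \eqref{eq:square} is acyclic. So $\rho'_*$ and $\rho_*$ induce isomorphisms
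\[\ker\phi_*\cong\Pi_i^\psi,\qquad\operatorname{coker}\phi_*\cong(\Pi_i)_\psi.\]
Comparing the long exact sequences of the top and bottom rows proves the first statement. The second follows from Lm.~\ref{lem:low}(1).
\end{proof}

\subsection{Split surjectivity over any field}

\begin{proof}[Proof of Th.~\ref{thA}]
We first show that $\upi_iR\to\upi_i\jj$ is a split surjection of sheaves over $k_0$. For $i\leq0$ this is Lm.~\ref{lem:low}(3). For $i\geq3$, and for $i\geq1$ if $p$ is odd, it follows from Pr.~\ref{prop:main} and Lm.~\ref{lem:low}(2). Two cases remain at $p=2$.

If $i=2$, the same two results show that
\[\upi_2\jj=(\upi_2F)_{(2)}\oplus\Z/2\{\etop^2\}.\]
The second summand splits too, as $\etop^2$ has order $2$ in the sphere.

If $i=1$, the defining fibre sequence gives an exact sequence
\[0\to(\Pi_2)_\psi\to\upi_1\jj\to\upi_1\kq_{(2)}\to0.\]
Here $(\Pi_2)_\psi=\KM_2/8$, as $\psi$ acts on $\Pi_2$ by $9$. By (F2), the unit induces an endomorphism of $\KM_2/8$ on the kernels of the maps to $\upi_1\kq_{(2)}$. This endomorphism is split surjective by Pr.~\ref{prop:main}. The endomorphism ring of $\KM_2/8$ is its double contraction $\Z/8$, so the endomorphism is invertible. Hence $\upi_1R\cong\upi_1\jj$.

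Since $R$ is a summand of $\1_{(p)}$, this proves the sheaf statement in weight zero. Contracting $w$ times gives weight $w$. Base change gives the sheaf statement over $k$, and evaluating at $k$ gives the statement for groups.

For the completed statement, we claim that $\upi_i\jj$ has finite exponent for $i\geq1$. By Pr.~\ref{prop:scalar} and (F3), $\psi-1$ acts on each graded piece of $\Pi_i$ either by $g^n-1$ or by $9^m(1+h)^{2m}-1$ with $n=4m$. The latter divides the nonzero integer $(9^m-1)(81^m-1)$ in $\GW(k_0)$, because $h^2=2h$. So $\Pi_i^\psi$ and $(\Pi_i)_\psi$ have finite exponent, and the claim follows from \eqref{eq:J} and Lm.~\ref{lem:low}. For $i=1$ and $p=2$ we also use that $\upi_1\kq=\Z/2\oplus\Gm/2$.

For $w\geq0$, the group $\pi_{w,w}\jj$ is $\GW(k)_{(2)}$, $\mathrm{W}(k)_{(2)}$, $\Z_{(p)}$ or $0$. None of these contains a nonzero divisible subgroup, as the powers of the fundamental ideal intersect in zero. Thus $\mathrm{Hom}(\Z/p^\infty,\pi_{s-1,w}\jj)=0$ for all $s$ and $w\geq0$, and so
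\[\pi_{s,w}\jj^\wedge_p=\mathrm{Ext}(\Z/p^\infty,\pi_{s,w}\jj).\]
Applying $\mathrm{Ext}(\Z/p^\infty,-)$ to a section, and then mapping to $\pi_{s,w}\1^\wedge_p$, gives the required section.
\end{proof}

\begin{proof}[Proof of Th.~\ref{thB}]
Pull $F$ and $e$ back to $k$. As $X$ is compact, its Nisnevich cohomology with strictly $\A^1$-invariant coefficients vanishes above some degree $d_0$ and commutes with localisation. Take $d>d_0+4$. The map $F\to\Omega^\infty\jj$ induced by $e-1$ is a $p$-local isomorphism on $\upi_i$ for $3\leq i<d$. Induction along the Postnikov towers shows that the composite
\[[\Sigma^3X,F]_{(p)}\xrightarrow{(e-1)_*}[\Sigma^\infty\Sigma^3X,\1_{(p)}]\to[\Sigma^\infty\Sigma^3X,\jj]\]
is an isomorphism. This gives a section. For fixed $d$, these sections are natural for all pointed maps between the spaces $\Sigma^3X$. For the second statement, take $X=S^{s-3,w}\wedge U_+$.
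\end{proof}

\subsection{Split surjectivity on synthetic homotopy groups}

\begin{proof}[Proof of Th.~\ref{thC}]
Complete all spectra at $2$. For $s>w\geq0$ this does not change $\pi_{s,w}\jj$, by the finite exponent proved above. By \cite{IS},
\[\pi_{*,*}\kq=\Z_2[\tau,\eta,\alpha,\beta]/(2\eta,\tau\eta^3,\eta\alpha,\alpha^2-4\beta),\]
with generators in degrees $(0,-1)$, $(1,1)$, $(4,2)$ and $(8,4)$. By (F1), $\pi_{*,*}K\cov2$ is the ideal $(\alpha,\beta)$. The map $\varphi$ is $\Z_2[\tau,\eta]$-linear, and it multiplies a monomial in $\alpha$ and $\beta$ of weight $n$ by $3^n-1$. For $s>0$, the long exact sequence gives the following.
\begin{enumerate}
\item[(i)] If $2w\leq s+1$, then $\tau\colon\pi_{s,w}\jj\to\pi_{s,w-1}\jj$ is bijective.
\item[(ii)] If $2w\geq s+2$, then $\pi_{s,w}\jj=\eta\cdot\pi_{s-1,w-1}\jj$.
\item[(iii)] If $s\geq4$ and $s-w\leq2$, then $\pi_{s,w}\jj=0$, except that $\pi_{s,s}\jj=\mathbf{F}_2\{\eta^s\}$.
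\end{enumerate}
In stem $0$ both modules are $\Z_2[\tau]$. In stems $1$, $2$ and $3$ the unit is surjective by Th.~\ref{thA} and (i). It is then bijective, as the known groups of the sphere have the same orders.

Fix $s\geq4$ and put $w_0=\lfloor(s+1)/2\rfloor$. We define a section $\mathsf{s}$ in stem $s$. In weights $w\geq w_0$ with $s-w\geq3$, use the section from Th.~\ref{thB}, for a single large $d$. Put $\mathsf{s}(\eta^s)=\eta^s$. Extend $\tau$-linearly to weights below $w_0$ using (i).

It remains to check that $\mathsf{s}(\tau x)=\tau\mathsf{s}(x)$ when $x$ has weight $w>w_0$. If $s-w\leq2$, this follows from (iii) and the relation $\tau\eta^4=0$ in the sphere. Otherwise, write $x=\eta y$ using (ii), and let $\tilde y$ be the lift of $y$ given by Th.~\ref{thB} for the same $d$. Both $\eta$ and $\etop=\tau\eta$ are represented by unstable maps between the spheres involved. Naturality then gives
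\[\mathsf{s}(\tau x)=\mathsf{s}(\etop y)=\etop\tilde y=\tau\eta\tilde y=\tau\mathsf{s}(x).\qedhere\]
\end{proof}

Inverting $\tau$ in Th.~\ref{thC} gives a section of the topological unit map which respects the (modified) Adams--Novikov filtrations, as in \cite[Th.D]{CD}.

\end{document}
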